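\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bB}{\bar B}
\newcommand{\cC}{{\cal C}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}
\title{\bf Existence theorems and the sharp regularity threshold for the ideal MHD equations in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We first prove that the ideal incompressible MHD equations in $\R^n$ are locally well-posed in $H^s$, $s>\frac{n+1}2$, for arbitrary data whose magnetic field stays away from zero. This is half a derivative below the classical exponent. The result holds more generally in $B^{1+(n-1)/p}_{p,1}$, $1<p<\infty$. We then show that perturbations of a uniform field which belong to $B^n_{1,1}$ and are small in the scale invariant norm of $\dot B^n_{1,1}$ exist globally and scatter. Finally, we prove by norm inflation that these exponents are optimal and that zeros of the magnetic field cannot be allowed. The main tool is a commutator estimate, obtained from Bony's decomposition, in which an interaction estimate for the two families of Alfv\'en waves takes the place of Bernstein's inequality.

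\section{Introduction}

This paper deals with the ideal incompressible magnetohydrodynamics equations in $\R^n$, $n\ge2$:
\begin{equation}\label{1.1}
\left\{\begin{aligned}
&u_t+u\cdot\na u-b\cdot\na b+\na\Pi=0,\\
&b_t+u\cdot\na b-b\cdot\na u=0,\\
&\na\cdot u=\na\cdot b=0,\\
&u(0,x)=u_0(x),\quad b(0,x)=b_0(x).
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $b$ is the magnetic field and $\Pi$ is the total pressure. At spatial infinity $(u,b)$ tends to $(0,\bB)$, where $\bB$ is a constant vector. The system models an inviscid, perfectly conducting plasma. It is what remains of the two-fluid model of \cite{CM} when dissipation, electron inertia and the Hall effect are dropped.

The characteristic feature of \eqref{1.1} is the propagation of Alfv\'en waves in both directions along the magnetic field. Introduce the Els\"asser variables
$$Z^\pm=u\pm b,\qquad z^\pm=Z^\pm\mp\bB,\qquad z=(z^+,z^-).$$
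Eliminating the pressure with the Leray projector $\PP$, we write \eqref{1.1} as
\begin{equation}\label{1.2}
\pa_tz^\pm\mp\bB\cdot\na z^\pm+\PP(z^\mp\cdot\na z^\pm)=0,\qquad \na\cdot z^\pm=0,\qquad z(0)=z_0 .
\end{equation}
Thus $z^+$ is carried by $Z^-$, and $z^-$ by $Z^+$. The energy method, in which the constant $\bB$ plays no role, gives the following classical result (see \cite{Sch,Sec,CKS}).

\medskip
\noindent{\bf Theorem A.} {\it Let $s>\frac n2+1$ and let $z_0\in H^s$ be divergence free. Then \eqref{1.2} has a unique maximal solution $z\in C([0,T^*);H^s)$. If $T^*<\infty$, then $\int_0^{T^*}\|\na z\|_\infty dt=\infty$.}
\medskip

It was extended to $B^{1+n/p}_{p,1}$ by Miao and Yuan \cite{MY}, and to Triebel--Lizorkin spaces in \cite{CMZ}. All of these spaces consist of Lipschitz functions. For the Euler equations the exponent $\frac n2+1$ is optimal, as shown by Bourgain and Li \cite{BL}. Ill-posedness results for MHD in supercritical Sobolev spaces can be found in \cite{WYY}.

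On the other hand, the two families of waves cross with relative velocity $2b$, so one may hope to do better when $b\ne0$. Recently Giardi \cite{Gia} constructed local $H^s$ solutions below the classical threshold for data with $b_0\equiv\bB\neq0$. See also H.~Zhang \cite{Zh}, and Andersson and Kapitanski \cite{AK} for neo-Hookean materials. The assumption $b_0\equiv\bB$ turns $b\cdot\na$ into a constant coefficient derivative in Lagrangian coordinates. It is not preserved by the flow, so such a result cannot be restarted at a later time. As far as we know, it has remained open whether \eqref{1.1} is well-posed below $\frac n2+1$ for general data, and where the true threshold lies. Our first aim is to answer these questions. Set
$$s_p=1+\frac{n-1}p,\qquad\hbox{so that}\quad s_2=\frac{n+1}2 .$$

\begin{Theorem}\label{Th1}
Let $1<p<\infty$ and $1\le r<\infty$, and assume either $s>s_p$, or $s=s_p$ and $r=1$. Let $z_0\in B^s_{p,r}$ be divergence free, with
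\begin{equation}\label{1.3}
\|z_0\|_{B^{s_p}_{p,1}}<M,\qquad \inf_{\R^n}|b_0|>m>0 .
\end{equation}
Then there is $T=T(n,p,\bB,M,m)>0$ such that \eqref{1.2} has a solution $z\in C([0,T];B^s_{p,r})$ with $|b|\ge m/2$. It is the only solution in $L^\infty(0,T;B^{s_p}_{p,1})$. The map $z_0\mapsto z$ is continuous from the subset \eqref{1.3} of $B^s_{p,r}$ to $C([0,T];B^s_{p,r})$. If $[0,T^*)$ is the maximal interval on which the solution exists with $\inf_x|b(t,x)|>0$, and $T^*<\infty$, then
\begin{equation}\label{1.4}
\lim_{t\to T^*}\Big(\|z(t)\|_{B^{s_p}_{p,1}}+\big\|\,|b(t)|^{-1}\big\|_\infty\Big)=\infty .
\end{equation}
In particular, \eqref{1.1} is locally well-posed in $H^s$ for every $s>\frac{n+1}2$ if $\inf|b_0|>0$.
\end{Theorem}

It is natural to ask next when these solutions are global. For small perturbations of a uniform field, global existence was discovered by Bardos, Sulem and Sulem \cite{BSS}. He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CL} and Wei and Zhang \cite{WZ} developed this theory and included viscosity, and Li and Yu \cite{LY} studied the scattering fields. In these works the data are at least Lipschitz, and are small in weighted Sobolev or H\"older norms. Such norms do not respect the scaling
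\begin{equation}\label{1.5}
z(t,x)\mapsto z(\lambda t,\lambda x)
\end{equation}
of \eqref{1.2}. Since $s_1=n$, the homogeneous version of the space $B^{s_p}_{p,1}$ with $p=1$ is invariant under \eqref{1.5}. Our second aim is a global theory at this level.

\begin{Theorem}\label{Th2}
There is $\ep_0=\ep_0(n)>0$ with the following property. Let $\bB\ne0$, and let $z_0\in B^n_{1,1}$ be divergence free with
\begin{equation}\label{1.6}
\|z_0\|_{\dot B^n_{1,1}}\le\ep_0|\bB| .
\end{equation}
Then \eqref{1.2} has a unique global solution $z\in C([0,\infty);B^n_{1,1})$ such that
\begin{equation}\label{1.7}
\sum_{j\ge-1}2^{jn}\big\|(\pa_t+Z^\mp\cdot\na)\Delta_jz^\pm\big\|_{L^1((0,T)\times\R^n)}<\infty\qquad\hbox{for all }T<\infty .
\end{equation}
It satisfies $\sup_t\|z(t)\|_{\dot B^n_{1,1}}\le C\|z_0\|_{\dot B^n_{1,1}}$, and it depends continuously on $z_0$ in $B^n_{1,1}$, uniformly in $t\ge0$. It is smooth if $z_0\in\bigcap_sB^s_{1,1}$. Moreover, there are $z_\infty^\pm\in B^n_{1,1}$ such that
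$$\lim_{t\to\infty}\|z^\pm(t)-z^\pm_\infty(\cdot\pm t\bB)\|_{B^n_{1,1}}=0 .$$
\end{Theorem}

Our last result shows that the hypotheses are sharp. Note that $(a^0(x+t\bB),0)$ solves \eqref{1.2} for every divergence free $a^0$. Its initial magnetic field is $\bB+\frac12a^0$.

\begin{Theorem}\label{Th3}
Let $1\le p<\infty$, $1\le r\le\infty$ and $s>1$, and let $a^0\in C_c^\infty$ be divergence free. Assume one of the following:
\begin{itemize}
\item[{\rm(I)}] $\bB\ne0$, $a^0=0$, and either $s<s_p$, or $s=s_p$ and $r>1$;
\item[{\rm(II)}] $\bB+\frac12a^0$ has a zero, and either $s<1+\frac np$, or $s=1+\frac np$ and $r>1$.
\end{itemize}
Then for every $\ep\in(0,1)$ there is a divergence free $z_0\in C_c^\infty$ whose smooth solution exists on $[0,\ep]$ and satisfies
$$\|z_0-(a^0,0)\|_{B^s_{p,r}}+\|z_0-(a^0,0)\|_\infty\le\ep,\qquad \|z^-(\ep)\|_{B^s_{p,r}}\ge\ep^{-1}.$$
\end{Theorem}

Our starting point is the way Chen and Miao \cite{CM} treat the two-fluid system. They localize in frequency, write the nonlinear terms as commutators, and estimate these through Bony's decomposition \cite{Bon}, so that the Lipschitz norm does not appear. In \cite{CM} the missing regularity is supplied by the dissipation, which \eqref{1.1} lacks. Here we use instead that every term of the decomposition is the product of a block of $z^+$ and a block of $z^-$. Two particles carried by $Z^+$ and $Z^-$ pass within distance $2^{-k}$ of each other in a time $O(2^{-k})$. After integration in time, this improves the Bernstein factor $2^{kn/p}$ to $2^{k(n-1)/p}$.

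We prove this gain with an interaction functional, which needs no flow map and no Lipschitz bound. Functionals of this kind go back to Glimm \cite{Gli} and Bony \cite{Bon2}. They were used to derive bilinear estimates for dispersive equations by Planchon and Vega \cite{PV} and by Ifrim and Tataru \cite{IT}. They are also related to Alinhac's ghost weight \cite{Ali}. Theorem \ref{Th3} follows the strategy of \cite{BL}, namely a large deformation acting on a high frequency perturbation, with the geometric optics of \cite{FV,LH}.

\begin{Remark}
By Theorems \ref{Th1} and \ref{Th3}, among the exponents $s>1$, local well-posedness in $H^s$ for non-vanishing magnetic fields holds if and only if $s>\frac{n+1}2$. In $\R^3$ the threshold is $H^2$ instead of $H^{5/2}$. By case (II), a single zero of the field can bring the threshold back to $\frac n2+1$. We claim no novelty for existence in $H^s$ when $b_0$ is constant. Theorem \ref{Th1} needs no smallness and no condition on the geometry of the field lines.
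\end{Remark}

\begin{Remark}
The data in Theorem \ref{Th2} need not be H\"older continuous, and no weight is used. Theorem \ref{Th3} shows that the estimates fail in $B^n_{1,r}$ for every $r>1$. For a wave packet of amplitude $A$, length $\ell_\parallel$ and width $\ell_\perp\le\ell_\parallel$, the norm in \eqref{1.6} is of order $A\ell_\parallel/\ell_\perp$. So \eqref{1.6} says that the packet lies below the critical balance of Goldreich and Sridhar \cite{GS}.
\end{Remark}

\begin{Remark}
We do not treat the range $s\le1$. We also do not know whether uniqueness in Theorem \ref{Th2} holds without \eqref{1.7}. For $p>1$ the analogous condition is automatic, by Proposition \ref{P3.2}.
\end{Remark}

\noindent{\bf Notation:} We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$ and $p'$ for the conjugate exponent. The norm of a pair is the sum of the norms of its components. Constants $C,c>0$ may change from line to line. Unless other parameters are indicated, they depend only on $n$ and on the indices of the spaces involved.

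\section{Preliminaries}

Fix a smooth radial function $\chi$ which equals $1$ for $|\xi|\le\frac34$ and vanishes for $|\xi|\ge\frac43$. Put $\varphi(\xi)=\chi(\xi/2)-\chi(\xi)$ and
$$\Delta_{-1}=\chi(D),\qquad \Delta_j=\varphi(2^{-j}D),\qquad S_j=\chi(2^{-j}D)=\sum_{k<j}\Delta_k\qquad(j\ge0).$$
Frequency indices range over $j\ge-1$. For a sequence $\alpha=(\alpha_j)$ we set
$$|\alpha|_s=\sum_j2^{js}|\alpha_j| .$$

\begin{Def}
The norm of the Besov space $B^s_{p,r}$ is $\|f\|_{B^s_{p,r}}=\|(2^{js}\|\Delta_jf\|_p)_j\|_{\ell^r}$. The homogeneous norm in \eqref{1.6} is $\|f\|_{\dot B^n_{1,1}}=\sum_{j\in\Z}2^{jn}\|\varphi(2^{-j}D)f\|_1$.
\end{Def}

\begin{Proposition}\label{P2.1}
Let $1\le p<\infty$.

{\rm(i)} $H^s=B^s_{2,2}$, and $B^s_{p,r}\hookrightarrow B^{s'}_{p,1}$ for $s'<s$. Moreover $B^{1+n/p}_{p,1}\hookrightarrow W^{1,\infty}$.

{\rm(ii)} For $s\ge s_p$, the space $B^{s}_{p,1}$ is an algebra embedded in $W^{1,p}\cap L^\infty$. If $p>1$, it is also embedded in $C^{1-1/p}$.

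{\rm(iii)} $\|\Delta_j\PP\dv F\|_p\le C2^j\|F\|_p$ for all $j\geq-1$, and $\PP\dv$ maps $B^s_{p,r}$ into $B^{s-1}_{p,r}$.

{\rm(iv)} $\|f\|_{B^s_{p,1}}\le C\|f\|_p^{1-s/\nu}\|f\|_{W^{\nu,p}}^{s/\nu}$ for $0<s<\nu$, $\nu\in{\mathbb N}$.

{\rm(v)} Let $(f_N)$ converge in $B^s_{p,r}$, $r<\infty$. Then there is a sequence $\omega_j\to\infty$ with $1\le\omega_j\le\omega_{j+1}\le2\omega_j$ such that $\sup_N\|(2^{js}\omega_j\|\Delta_jf_N\|_p)_j\|_{\ell^r}<\infty$.
\end{Proposition}

For (i)--(iv) see \cite{BCD}. The case $j=-1$ of (iii) follows by summing over the homogeneous blocks. For (v), choose $j_1<j_2<\cdots$ so that the blocks $j\ge j_i$ contribute at most $4^{-i}$ to the norm of every $f_N$. Then take $\omega_j=2^i$ for $j_i\le j<j_{i+1}$, and $\omega_j=1$ for $j<j_1$.

In the rest of this section and in Section 3, $p\in[1,\infty)$ is fixed and $\sigma=\frac{n-1}p$, so that $s_p=1+\sigma$.

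\begin{Def}
A {\it solution} on a compact interval $I$ is a pair of divergence free fields $z\in L^\infty(I;B^{s_p}_{p,1})$ satisfying the equations \eqref{1.2} in the sense of distributions.
\end{Def}

Let $z$ be a solution whose norm is at most $M$. By Proposition \ref{P2.1},
\begin{equation}\label{2.1}
\|\pa_tz\|_{L^\infty(I;B^\sigma_{p,1})}\le C(M,\bB).
\end{equation}
We take the representative that is continuous in $B^\sigma_{p,1}$. By Fatou's lemma, $\|z(t)\|_{B^{s_p}_{p,1}}\le M$ for every $t$. Bernstein's inequality bounds $\|\Delta_j(z(t)-z(t'))\|_\infty$ by $C(M,\bB)\min(2^{-j/p'},|t-t'|2^{j/p})$. Hence for $p>1$
\begin{equation}\label{2.2}
\|z(t)-z(t')\|_\infty\le C(M,\bB)|t-t'|^{1/p'} .
\end{equation}

We call a datum {\it smooth} if it belongs to $H^s\cap B^s_{p,1}$ for all $s$. The corresponding solution from Theorem A is continuous in time with values in each $B^s_{p,1}$. This follows from \eqref{1.2} and Proposition \ref{P2.1}(iii), because $z^-\otimes z^+$ is continuous with values in $W^{\nu,1}\cap W^{\nu,\infty}$ for all $\nu$.

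Given a solution on $I=[t_0,t_1]$, put $D^\pm=\pa_t+Z^\mp\cdot\na$. For $f\in W^{1,p}(I\times\R^n)$ define
$$\|f\|_{\pm,I}=\|f(t_0)\|_p+\int_I\|D^\pm f\|_p\,dt .$$
Since $Z^\mp$ is bounded and divergence free,
\begin{equation}\label{2.3}
\sup_{t\in I}\|f(t)\|_p\le\|f\|_{\pm,I}.
\end{equation}
Finally, let $K_k(x)=2^{kn}(1+2^k|x|)^{-n-1}$.

\begin{Def}
A solution is {\it $\kappa$-transversal} on $I$ if
\begin{equation}\label{2.4}
\int_{I'}\iint K_k(x-y)|f(t,x)|^p|g(t,y)|^p\,dx\,dy\,dt\le\kappa^p\,2^{k(n-1)}\|f\|_{+,I'}^p\|g\|_{-,I'}^p
\end{equation}
for all subintervals $I'\subset I$, all $k\ge-1$ and all $f,g\in W^{1,p}(I'\times\R^n)$.
\end{Def}

Lemma \ref{LA.1} in the Appendix shows that this property holds when the magnetic field does not vanish.

\section{Local existence and uniqueness}

For divergence free $f,g$ we use the commutator
$$\cC_j(f,g)=f\cdot\na\Delta_jg-\Delta_j\PP(f\cdot\na g),$$
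which includes the pressure. Applying $\Delta_j$ to \eqref{1.2} gives
\begin{equation}\label{3.1}
D^\pm\Delta_jz^\pm=\cC_j(z^\mp,z^\pm).
\end{equation}
Set
$$X_j(I)=\|\Delta_jz^+\|_{+,I}+\|\Delta_jz^-\|_{-,I},\qquad X_j^0=\|\Delta_jz(t_0)\|_p .$$
We call $(w_j)$ an {\it $L$-weight} if $0<w_j\le w_{j+1}\le2^Lw_j$ for all $j$. We first derive the a priori estimates. They are valid also for $p=1$, in which case $|I|^{1/p'}=1$.

\begin{Proposition}\label{P3.1}
For every $L\ge n+1$ there is $\ep_L>0$ with the following property. Let $z$ be a $\kappa$-transversal solution on $I=[t_0,t_1]$ such that
\begin{equation}\label{3.2}
|X(I)|_{s_p}<\infty,\qquad \kappa|I|^{1/p'}\|z(t_0)\|_{B^{s_p}_{p,1}}\le\ep_L .
\end{equation}
Then for every $L$-weight $w$ and every $r\in[1,\infty]$,
\begin{equation}\label{3.3}
\|(w_jX_j(I))_j\|_{\ell^r}\le2\|(w_jX^0_j)_j\|_{\ell^r}.
\end{equation}
If $\tilde z$ is a second solution satisfying the same hypotheses, then
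\begin{equation}\label{3.4}
\sup_{t\in I}\|z(t)-\tilde z(t)\|_{B^\sigma_{p,1}}\le2\|z(t_0)-\tilde z(t_0)\|_{B^\sigma_{p,1}}.
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{A.5}, Lemma \ref{LA.2} applies to the pairs $(z^\mp,z^\pm)$ with $\alpha=\beta=X(I)$. From \eqref{3.1}, \eqref{A.7} and H\"older's inequality in time we get
$$X_j\le X_j^0+C\kappa|I|^{1/p'}|X|_{s_p}\sum_{l\ge j-4}2^{j-l}X_l .$$
Since $w_j\le2^{4L}w_l$ for $l\ge j-4$, Young's inequality for series gives
\begin{equation}\label{3.5}
\|wX\|_{\ell^r}\le\|wX^0\|_{\ell^r}+C_L\kappa|I|^{1/p'}|X|_{s_p}\|wX\|_{\ell^r}.
\end{equation}
Take first $w_j=2^{js_p}$ and $r=1$, on the intervals $[t_0,t]$. The function $\Theta(t)=|X([t_0,t])|_{s_p}$ is finite and continuous, and
$$\Theta(t)\le\Theta(t_0)+C_L\kappa|I|^{1/p'}\Theta(t)^2,\qquad \Theta(t_0)=\|z(t_0)\|_{B^{s_p}_{p,1}}.$$
If $C_L\ep_L\le\frac18$, it follows that $\Theta\le2\Theta(t_0)$ on $I$. The coefficient of $\|wX\|_{\ell^r}$ on the right of \eqref{3.5} is then at most $\frac14$. We apply \eqref{3.5} to the bounded $L$-weights $\min(w_j,N)$, for which both sides are finite, and let $N\to\infty$. This proves \eqref{3.3}.

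Next let $\delta^\pm=z^\pm-\tilde z^\pm$, and mark with a tilde the objects attached to $\tilde z$. We write the two equations for the difference asymmetrically:
\begin{align*}
D^+\Delta_j\delta^+&=\cC_j(z^-,\delta^+)-\Delta_j\PP(\delta^-\cdot\na\tilde z^+),\\
\tilde D^-\Delta_j\delta^-&=\cC_j(\tilde z^+,\delta^-)-\Delta_j\PP(\delta^+\cdot\na z^-).
\end{align*}
Let $Y_j$ be the sum of $\|\Delta_j\delta^+\|_{+,I}$, formed with $D^+$, and $\|\Delta_j\delta^-\|_{-,I}$, formed with $\tilde D^-$. By \eqref{2.1} and Bernstein's inequality, $|Y|_\sigma<\infty$.

Only two pairs occur on the right-hand sides. The pair $(\delta^+,z^-)$ is measured with $(D^+,D^-)$, so the transversality of $z$ applies to it. The pair $(\tilde z^+,\delta^-)$ is measured with $(\tilde D^+,\tilde D^-)$, so the transversality of $\tilde z$ applies to it. Therefore \eqref{A.5} and \eqref{A.8} yield
$$|Y|_\sigma\le\|\delta(t_0)\|_{B^\sigma_{p,1}}+C\kappa|I|^{1/p'}\big(|X|_{s_p}+|\tilde X|_{s_p}\big)|Y|_\sigma\le\|\delta(t_0)\|_{B^\sigma_{p,1}}+4C\ep_L|Y|_\sigma .$$
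After decreasing $\ep_L$, this and \eqref{2.3} give \eqref{3.4}.
\end{proof}

The first condition in \eqref{3.2} is clear for smooth solutions. For $p>1$ it holds for all transversal solutions, and this will give unconditional uniqueness.

\begin{Proposition}\label{P3.2}
If $p>1$ and $z$ is a $\kappa$-transversal solution on $I$, then $|X(I)|_{s_p}<\infty$.
\end{Proposition}

\begin{proof}
Here the constants may depend on $z$, $\kappa$ and $I$, but not on the integer $J\geq-1$ below. Let $M=\sup_I\|z\|_{B^{s_p}_{p,1}}$ and $\gamma=1+\frac\sigma2$. Put
$$F_j(t)=\sum_\pm\|D^\pm\Delta_jz^\pm(t)\|_p,\qquad H_J=1+\int_I\sum_{j\le J}2^{js_p}F_j\,dt .$$
We have to show that $H_J$ is bounded. By \eqref{2.1} and Bernstein's inequality, $|F(t)|_\sigma\le C$. Hence
\begin{equation}\label{3.6}
H_J\le C2^{J}.
\end{equation}
Fix $J$ and let $G(t)=\sum_j2^{js_p-\gamma(j-J)_+}F_j(t)$. Then
$$1+\int_IG\,dt\le\sum_{i\ge0}2^{-\gamma i}H_{J+i}=:\bar H_J,$$
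which is finite by \eqref{3.6}, since $\gamma>1$. Cut $I$ into $N\le\bar H_J$ intervals $I'$ with $\int_{I'}G\,dt\le1$. On each of them $|X(I')|^{(J)}\le M+1$, in the notation of Lemma \ref{LA.2}. By \eqref{3.1} and \eqref{A.9},
$$\int_{I'}\sum_{j\le J}2^{js_p}F_j\,dt\le C\kappa(M+1)^2|I'|^{1/p'} .$$
H\"older's inequality gives $\sum|I'|^{1/p'}\le|I|^{1/p'}N^{1/p}$, so that
$$H_J\le C\bar H_J^{1/p}\qquad\hbox{for all }J.$$
Suppose now that $H_J\le A2^{\theta(J+1)}$ for all $J$, with some $\theta\in[0,1]$. Since $\gamma>1$, the last inequality gives $H_J\le C_1A^{1/p}2^{\theta(J+1)/p}$ for all $J$, with $C_1$ independent of $A$ and $\theta$. We start from \eqref{3.6} and iterate. The exponents $\theta$ tend to $0$ and the constants $A$ tend to $C_1^{p'}$. Hence $H_J\le C_1^{p'}$.
\end{proof}

We can now prove Theorem \ref{Th1}.

\medskip
\noindent{\bf Existence for smooth data.} Let $z_0$ be smooth and satisfy \eqref{1.3}. Consider an interval $[0,T_1]$, $T_1\le1$, on which the solution of Theorem A exists and satisfies $\|z\|_{B^{s_p}_{p,1}}\le3M$ and $|b|\ge m/2$. By Lemma \ref{LA.1}(ii), it is $\kappa$-transversal there, with $\kappa=\kappa(M,m,\bB)$. Choose $T\le1$ so that
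$$\kappa T^{1/p'}M\le\ep_{n+1},\qquad C(3M,\bB)T^{1/p'}\le m/4,$$
with the constant of \eqref{2.2}. If $T_1\le T$, then \eqref{3.3} and \eqref{2.2} give on $[0,T_1]$
$$\|z\|_{B^{s_p}_{p,1}}\le2M,\qquad |b|\ge\tfrac34m,\qquad \|\na z\|_\infty\le C\|z_0\|_{B^{1+n/p}_{p,1}} .$$
By continuity and Theorem A, the solution exists on $[0,T]$ and satisfies there
\begin{equation}\label{3.7}
\|z\|_{B^{s_p}_{p,1}}\le2M,\qquad |b|\ge m/2 .
\end{equation}

\medskip
\noindent{\bf Rough data and continuous dependence.} Let $z,\tilde z$ be any solutions on $[0,T]$ satisfying \eqref{3.7}, and let $L\ge n+1$. By Lemma \ref{LA.1}(ii) and Proposition \ref{P3.2}, Proposition \ref{P3.1} applies on every subinterval shorter than some $\tau(L,M,m,\bB)>0$. Iterating it, we get for every $L$-weight $w$
\begin{gather}
\Big\|\big(w_j\sup_{[0,T]}\|\Delta_jz\|_p\big)_j\Big\|_{\ell^r}\le C_2\big\|(w_j\|\Delta_jz(0)\|_p)_j\big\|_{\ell^r},\label{3.8}\\
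\sup_{[0,T]}\|z-\tilde z\|_{B^\sigma_{p,1}}\le C_2\|z(0)-\tilde z(0)\|_{B^\sigma_{p,1}},\label{3.9}
\end{gather}
where $C_2=C_2(L,M,m,\bB)$.

Now let $z^N$ be solutions satisfying \eqref{3.7} whose data converge to $z_0$ in $B^s_{p,r}$. We argue as in the frequency envelope method (see \cite{Tao}). By \eqref{3.9}, $(z^N)$ is a Cauchy sequence in $C([0,T];B^\sigma_{p,1})$. We use \eqref{3.8} with $w_j=2^{js}\omega_j$, where $\omega$ comes from Proposition \ref{P2.1}(v), and with $L=\max(s,n)+1$. This shows that
$$\sup_N\sup_{[0,T]}\|(1-S_J)z^N\|_{B^s_{p,r}}\to0\qquad\hbox{as }J\to\infty .$$
Hence $(z^N)$ converges in $C([0,T];B^s_{p,r})$. The limit is a solution with datum $z_0$, and it satisfies \eqref{3.7}.

The fields $\PP\phi$, with $\phi$ in the Schwartz class, are smooth and are dense among the divergence free fields of $B^s_{p,r}$. Choosing such data for $z^N$ gives existence. Choosing arbitrary convergent data gives continuous dependence.

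\medskip
\noindent{\bf Uniqueness and continuation.} Let $\tilde z\in L^\infty(0,T;B^{s_p}_{p,1})$ be another solution with datum $z_0$. Let $t_0$ be the largest time such that $z=\tilde z$ on $[0,t_0]$, and suppose $t_0<T$. By \eqref{2.2}, $|\tilde b|\ge m/4$ on some interval $[t_0,t_0+\tau]$. By Lemma \ref{LA.1}(ii) and Proposition \ref{P3.2}, both solutions satisfy the hypotheses of Proposition \ref{P3.1} there, if $\tau$ is small enough. Then \eqref{3.4} gives $z=\tilde z$ on $[t_0,t_0+\tau]$, a contradiction.

Finally, the existence time depends on the datum only through $M$ and $m$. If \eqref{1.4} failed, we could restart the solution at a time close to $T^*$ and continue it past $T^*$. This proves Theorem \ref{Th1}. \qed

\section{Global existence and scattering}

In this section we prove Theorem \ref{Th2}. We take $p=1$, so that $s_p=n$ and $\sigma=n-1$. We may assume $z_0\neq0$, as the argument below applies to the zero datum without rescaling.

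The scaling \eqref{1.5} with $\lambda=2^i$ preserves the norm of $\dot B^n_{1,1}$ and multiplies the $L^1$ norm by $\lambda^{-n}$. It also preserves \eqref{1.7}, because it shifts the high frequency blocks and each single block gives a finite contribution. Taking $\lambda$ large, we may therefore assume that
$$\|z_0\|_{B^n_{1,1}}\le2\|z_0\|_{\dot B^n_{1,1}}\le2\ep_0|\bB| .$$

\medskip
\noindent{\bf The a priori bound.} Let $z$ be a solution on $[0,T]$ with $|X([0,T])|_n<\infty$ and $\|z(0)\|_{B^n_{1,1}}\le3\ep_0|\bB|$. By \eqref{2.3}, $z\in C([0,T];B^n_{1,1})$, so $\|z(t)\|_\infty$ is continuous. As long as $\|z\|_\infty\le|\bB|/2$, Lemma \ref{LA.1}(i) gives $\kappa$-transversality with $\kappa=C/|\bB|$. If $\ep_0$ is small, \eqref{3.2} holds with $L=n+1$, and \eqref{3.3} gives
$$\|z\|_\infty\le C\|z(0)\|_{B^n_{1,1}}\le|\bB|/4 .$$
By continuity, Proposition \ref{P3.1} applies on all of $[0,T]$, whatever $T$ is. In particular,
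\begin{equation}\label{4.1}
|X([0,T])|_n\le2\|z(0)\|_{B^n_{1,1}} .
\end{equation}
Uniqueness in the class \eqref{1.7} now follows from \eqref{3.4}.

\medskip
\noindent{\bf Existence.} For smooth data, \eqref{3.3} with $w_j=2^{j(n+1)}$ bounds $\|\na z\|_\infty$ uniformly in time. By Theorem A the solution is global and smooth.

For general data, let $z^N$ be the solution with the smooth datum $S_Nz_0$, for $N$ large. By \eqref{3.4}, $(z^N)$ is a Cauchy sequence in $L^\infty(0,\infty;B^{n-1}_{1,1})$. By \eqref{3.3} with $w_j=2^{jn}\omega_j$, its high frequency tails are small in $B^n_{1,1}$, uniformly in $N$ and $t$. Hence $z^N$ converges in $B^n_{1,1}$, uniformly in $t\ge0$, to a solution $z$.

The right-hand sides of \eqref{3.1} converge in $L^\infty(0,\infty;L^1)$ for each $j$. By Fatou's lemma, $z$ satisfies \eqref{4.1} for all $T$. This gives \eqref{1.7} and the bound in $\dot B^n_{1,1}$. The same convergence argument, applied to an arbitrary convergent sequence of data, gives continuous dependence.

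\medskip
\noindent{\bf Scattering.} By \eqref{A.8} and \eqref{4.1},
$$\int_0^\infty\|\PP(z^\mp\cdot\na z^\pm)\|_{B^{n-1}_{1,1}}dt\le C|\bB|^{-1}\|z_0\|^2_{B^n_{1,1}} .$$
By \eqref{1.2}, the functions $z^\pm(t,\cdot\mp t\bB)$ therefore have limits $z^\pm_\infty$ in $B^{n-1}_{1,1}$ as $t\to\infty$. Since $\sum_j2^{jn}\sup_{t\ge0}\|\Delta_jz(t)\|_1<\infty$, the convergence holds in $B^n_{1,1}$. This proves Theorem \ref{Th2}. \qed

\section{Norm inflation}

The proof of Theorem \ref{Th3} rests on the following amplification property of a pure Alfv\'en wave. We write $(\na V)_{il}=\pa_lV_i$.

\begin{Proposition}\label{P5.1}
Let $a\in C_c^\infty$ be divergence free, and let $\Psi_t$ be the flow of $V=2\bB+a$. Let $\tau>0$, $x_0\in\R^n$ and $|\xi_0|=1$, and put
$$\Lambda=|\na\Psi_\tau(x_0)^{-T}\xi_0| .$$
Let $s>1$, $1\le p<\infty$ and $\delta>0$. Then there is a divergence free $v_0\in C_c^\infty$ with $\|v_0\|_{B^s_{p,1}}+\|v_0\|_\infty\le\delta$ such that the smooth solution with datum $(a,v_0)$ exists on $[0,\tau]$ and
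$$\|z^-(\tau)\|_{B^s_{p,\infty}}\ge c\,\delta\Lambda^s,\qquad c=c(n,p,s)>0 .$$
\end{Proposition}

\begin{proof}
Write $z^+(t,x)=(a+\zeta)(t,x+t\bB)$ and $z^-(t,x)=v(t,x+t\bB)$. Then \eqref{1.2} becomes
\begin{equation}\label{5.1}
\pa_t\zeta+\PP(v\cdot\na\zeta+v\cdot\na a)=0,\qquad \pa_tv+\PP((V+\zeta)\cdot\na v)=0,\qquad\zeta(0)=0 .
\end{equation}

{\it Step 1. An approximate solution.} Let $D=\pa_t+V\cdot\na$, $\phi=\xi_0\cdot\Psi_t^{-1}$ and $\xi=\na\phi$. Then $D\phi=0$, $D\xi=-(\na V)^T\xi$ and $\xi\ne0$. Fix a nonzero function $\theta\in C_c^\infty$ and a unit vector $e_0\perp\xi_0$. Solve the linear equation
$$DA=\frac{\xi\cdot(\na V)A}{|\xi|^2}\,\xi,\qquad A(0)=A_0=\theta\Big(\frac{x-x_0}\rho\Big)e_0 .$$
Then $D(A\cdot\xi)=0$. Hence $A\cdot\xi=0$ and $D|A|^2=0$, and so
\begin{equation}\label{5.2}
\|A(t)\|_q=\rho^{n/q}\|\theta\|_q,\qquad1\le q\le\infty .
\end{equation}
We fix $\rho$ so small that $|\xi(\tau)|\ge\Lambda/2$ on the support of $A(\tau)$. Put
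$$\Omega_{il}=\frac{A_i\xi_l-\xi_iA_l}{|\xi|^2},\qquad W=\mu^{-1}\dv(\Omega\sin\mu\phi)=A\cos\mu\phi+\mu^{-1}(\dv\Omega)\sin\mu\phi,$$
where $(\dv\Omega)_i=\pa_l\Omega_{il}$. Since $\Omega$ is antisymmetric, $W$ is divergence free.

Below, $O(\cdot)$ and $o(\cdot)$ refer to $\mu\to\infty$, with all other parameters fixed and uniformly on $[0,\tau]$. We have $DA=\beta\xi$ for a smooth compactly supported scalar $\beta$. Hence $DW=\na(\mu^{-1}\beta\sin\mu\phi)+O(\mu^{-1})$ in $L^2$, so that
\begin{equation}\label{5.3}
\|\PP DW\|_2=O(\mu^{-1}).
\end{equation}
By Proposition \ref{P2.1}(iv), $\|W(0)\|_{B^s_{p,1}}\le C\mu^s\|A_0\|_p$ for large $\mu$. We choose
$$v_0=hW(0),\qquad h=c_0\,\delta\mu^{-s}\|A_0\|_p^{-1},$$
with $c_0=c_0(n,p,s)$ small. Then $v_0$ has the required size for large $\mu$.

{\it Step 2. Existence on $[0,\tau]$.} Choose $q\ge2$ with $1+\frac nq<s$, and let $E(t)=\|(\zeta,v)(t)\|_{B^{1+n/q}_{q,1}}$. By Proposition \ref{P2.1}(iv), $E(0)=O(\mu^{1+n/q-s})=o(1)$. From \eqref{5.1},
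$$(\pa_t+v\cdot\na)\Delta_j\zeta=\cC_j(v,\zeta)-\Delta_j\PP(v\cdot\na a),\qquad (\pa_t+(V+\zeta)\cdot\na)\Delta_jv=\cC_j(a+\zeta,v).$$
The classical estimate \eqref{A.10} gives $E(t)\le E(0)+C(a)\int_0^t(1+E)E\,dt'$. Thus $E$ stays small on $[0,\tau]$ when $\mu$ is large. By Theorem A the solution exists there.

{\it Step 3. The error.} Energy estimates for \eqref{5.1} give
$$\|v(t)\|_2=h\|W(0)\|_2,\qquad \|\zeta(t)\|_2\le t\|\na a\|_\infty\|v_0\|_2=O(h).$$
The difference $R=v-hW$ is divergence free, vanishes at $t=0$, and solves
$$\pa_tR+\PP((V+\zeta)\cdot\na R)=-h\,\PP(DW+\zeta\cdot\na W).$$
By \eqref{5.3} and $\|\na W\|_\infty=O(\mu)$, we get $\|R\|_2=h\,O(\mu^{-1}+h\mu)$. This is $o(h)$, because $s>1$.

{\it Step 4. The lower bound.} Since $\na\phi\neq0$, we have $\|W(t)\|_2^2\to\frac12\|A_0\|_2^2$ as $\mu\to\infty$. So at time $\tau$, for large $\mu$,
$$\langle v,W\rangle\ge\tfrac38h\|A_0\|_2^2,\qquad \|v\|_2\le h\|A_0\|_2,\qquad\|W\|_{p'}\le2\|A_0\|_{p'} .$$
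The divergence form of $W$ gives $\|S_JW(\tau)\|_2\le C2^J(\mu\Lambda)^{-1}\|A_0\|_2$. Choose $J$ with $2^J$ comparable to a small constant times $\mu\Lambda$, so that $|\langle v,S_JW\rangle|\le\frac14h\|A_0\|_2^2$. Then
$$\tfrac18h\|A_0\|_2^2\le\langle(1-S_J)v,W\rangle\le C(\mu\Lambda)^{-s}\|v(\tau)\|_{B^s_{p,\infty}}\|A_0\|_{p'} .$$
By \eqref{5.2}, $\|A_0\|_2^2\ge c\|A_0\|_p\|A_0\|_{p'}$. Hence $\|v(\tau)\|_{B^s_{p,\infty}}\ge ch\|A_0\|_p(\mu\Lambda)^s=cc_0\delta\Lambda^s$.
\end{proof}

We now prove Theorem \ref{Th3}, using Proposition \ref{P5.1} with $\tau=\ep$ and $\delta=\ep/2$. It suffices to find fields $a$ with
$$\|a-a^0\|_{B^s_{p,r}}+\|a-a^0\|_\infty\le\ep/2$$
for which $\Lambda$ is arbitrarily large. Let $s_*=s_p$ in case (I) and $s_*=1+\frac np$ in case (II). Since $B^{s_*}_{p,2}\hookrightarrow B^s_{p,1}$ for $s<s_*$, we may assume in this construction that $s=s_*$ and $r>1$. We take
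$$a=a^0+\sum_{k=1}^N\frac\eta k\,a_k,\qquad a_k=(\pa_2\psi_k,-\pa_1\psi_k,0,\dots,0),\qquad \Gamma=\sum_{k=1}^N\frac\eta k .$$
The functions $\psi_k\in C_c^\infty$ chosen below satisfy
\begin{equation}\label{5.4}
\|a_k\|_\infty\le C2^{-k},\qquad\|a_k\|_{W^{\nu,p}}\le C_\nu2^{k(\nu-s_*)}\quad(\nu\ge0),
\end{equation}
with constants that may depend on $\bB$. Taking $\nu=0$ and one $\nu>s_*$, we get $2^{js_*}\|\Delta_ja_k\|_p\le C2^{-c|j-k|}$. Since $(1/k)\in\ell^r$, it follows that $\|a-a^0\|_{B^{s_*}_{p,r}}+\|a-a^0\|_\infty\le C\eta$, uniformly in $N$. We fix $\eta$ small. Then $\Gamma\to\infty$ as $N\to\infty$.

\medskip
\noindent{\bf Case I. A uniform field.} After a rotation, $\bB=|\bB|e_1$. Write $x=(x_1,x')$ and let
$$\psi_k=4^{-k}\vartheta_1(x_1)\,\vartheta(2^kx').$$
Here $\vartheta_1\in C_c^\infty(\R)$ equals $1$ near $[0,2|\bB|]$, and $\vartheta\in C_c^\infty(\R^{n-1})$ equals $\frac12x_2^2$ near the origin. Then \eqref{5.4} holds with $s_*=s_p$. Near the segment from $0$ to $2\bB$ we have $V=(2|\bB|+\Gamma x_2)e_1$. For $x_0=0$ and $\xi_0=e_1$ this gives
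$$\Lambda=|e_1-\ep\Gamma e_2|\to\infty .$$

\medskip
\noindent{\bf Case II. A field with a zero.} Let $x_0$ be a zero of $2\bB+a^0$, and let
$$\psi_k=4^{-k}\vartheta(2^k(x-x_0)),$$
where $\vartheta\in C_c^\infty(\R^n)$ equals $x_1x_2$ near the origin. Then \eqref{5.4} holds with $s_*=1+\frac np$. Moreover,
$$V(x_0)=0,\qquad\na V(x_0)=\na a^0(x_0)+\Gamma\operatorname{diag}(1,-1,0,\dots,0).$$
For large $\Gamma$, this matrix has an eigenvalue with real part at most $-\Gamma/2$. Hence $\na\Psi_\ep(x_0)^{-T}=\exp(-\ep\na V(x_0)^T)$ has norm at least $e^{\ep\Gamma/2}$. A suitable $\xi_0$ gives $\Lambda\to\infty$. This proves Theorem \ref{Th3}. \qed

\section{Appendix}

We prove here the two estimates on which the paper rests. The first one is the interaction estimate.

\begin{Lemma}\label{LA.1}
Let $z$ be a solution on $I$.

{\rm(i)} If $\bB\ne0$ and $\|z^\pm\|_{L^\infty(I\times\R^n)}\le|\bB|/2$, then $z$ is $\kappa$-transversal with $\kappa^p=C/|\bB|$, whatever the length of $I$.

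{\rm(ii)} If $p>1$, $|I|\le1$, $\|z\|_{L^\infty(I;B^{s_p}_{p,1})}\le M$ and $|b|\ge m>0$, then $z$ is $\kappa$-transversal with $\kappa=\kappa(M,m,\bB)$.
\end{Lemma}

\begin{proof}
The hypotheses pass to subintervals, so we take $I'=I$. Let $\rho_+=|f|^p$ and $\rho_-=|g|^p$, which belong to $W^{1,1}(I\times\R^n)$. By \eqref{2.3},
$$\sup_I\|\rho_+\|_1\le\|f\|_{+,I}^p,\qquad\|D^+\rho_+\|_{L^1(I\times\R^n)}\le p\|f\|^p_{+,I},$$
and similarly for $\rho_-$. For a bounded Lipschitz function $\Phi(t,x,y)$ put
$${\cal D}\Phi=\pa_t\Phi+Z^-(t,x)\cdot\na_x\Phi+Z^+(t,y)\cdot\na_y\Phi .$$
Since $Z^\pm$ are divergence free, integration by parts gives
$$\frac d{dt}\iint\Phi\,\rho_+(x)\rho_-(y)=\iint({\cal D}\Phi)\rho_+\rho_-+\iint\Phi\,\big(\rho_-D^+\rho_++\rho_+D^-\rho_-\big).$$
Therefore
\begin{equation}\label{A.1}
\int_I\iint({\cal D}\Phi)\,\rho_+(t,x)\rho_-(t,y)\le(2+2p)\|\Phi\|_\infty\|f\|_{+,I}^p\|g\|_{-,I}^p .
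\end{equation}
Let $Q_k=2^k(1+4^k|x-y|^2)^{-1}$, and note that $K_k(x-y)\le2^{k(n-1)}Q_k$. It remains to find $\Phi$, bounded uniformly in $k$, such that ${\cal D}\Phi$ controls $Q_k$.

(i) Let $e=\bB/|\bB|$ and $\Phi=\arctan(2^ke\cdot(y-x))$. Since $e\cdot(Z^+(t,y)-Z^-(t,x))\ge|\bB|$, we have ${\cal D}\Phi\ge|\bB|Q_k$. So \eqref{A.1} gives \eqref{2.4}.

(ii) In this part the constants depend on $M$, $m$ and $\bB$, but not on $k$. Let $e=\bB+S_J(b-\bB)$. By Proposition \ref{P2.1}(ii), we can fix $J$ so that $\|e-b\|_\infty\le m/2$. Then $2e\cdot b\ge m^2$. By \eqref{2.1} and Bernstein's inequality, $e$, $\pa_te$ and $\na e$ are bounded by $C$. Put $\Theta=e(t,x)\cdot(y-x)$. Since $Z^+(t,y)-Z^-(t,x)=2b(t,x)+z^+(t,y)-z^+(t,x)$, we find
\begin{align*}
{\cal D}\Theta&=e\cdot(Z^+(t,y)-Z^-(t,x))+(\pa_te+Z^-\cdot\na e)\cdot(y-x)\\
&\ge m^2-C|x-y|^{1/p'}-C|x-y| .
\end{align*}
Fix $R>0$ so that ${\cal D}\Theta\ge m^2/2$ for $|x-y|\le R$. Let $\psi\ge0$ be smooth, supported in the ball of radius $R$, and equal to $1$ on the ball of radius $R/2$. Take
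$$\Phi=\psi(y-x)\arctan(2^k\Theta).$$
Since $|\Theta|\le C|x-y|$, we have ${\cal D}\Phi\ge c\,\psi(y-x)Q_k-C$. For $|x-y|\ge R/2$ we have $Q_k\le1/R$. Hence ${\cal D}\Phi\ge cQ_k-C$ everywhere. As $|I|\le1$, \eqref{A.1} gives \eqref{2.4}.
\end{proof}

To use Lemma \ref{LA.1} in Bony's decomposition, we replace each block $f_k=\Delta_kf$ by the majorant
$$f_k^\sharp=(K_k*|f_k|^p)^{1/p}.$$
The block $f_k$ is reproduced by convolution with a Schwartz function at scale $2^{-k}$. Also, $K_k(x+y)\le(1+2^k|y|)^{n+1}K_k(x)$. So H\"older's inequality gives the following pointwise form of Bernstein's inequality:
\begin{equation}\label{A.3}
|\na^\nu f_k(x+y)|\le C2^{k\nu}(1+2^k|y|)^{n+1}f_k^\sharp(x),\qquad\nu=0,1 .
\end{equation}
Since $K_k*K_l\le CK_{\min(k,l)}$, we also have
\begin{equation}\label{A.4}
\|f_k^\sharp g_l^\sharp\|_p^p\le C\iint K_{\min(k,l)}(x-y)|f_k(x)|^p|g_l(y)|^p\,dx\,dy .
\end{equation}
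Hence, for a $\kappa$-transversal solution,
\begin{equation}\label{A.5}
\|f_k^\sharp g_l^\sharp\|_{L^p(I\times\R^n)}\le C\kappa\,2^{\frac{n-1}p\min(k,l)}\|f_k\|_{\pm,I}\|g_l\|_{\mp,I}.
\end{equation}

The next lemma is the space-time counterpart of the commutator estimate in the appendix of \cite{CM}. In it, $\sigma$ is an arbitrary positive number. We put $\gamma=1+\frac\sigma2$ and
$$|\alpha|^{(J)}=\sum_k2^{(1+\sigma)k-\gamma(k-J)_+}\alpha_k .$$

\begin{Lemma}\label{LA.2}
Let $1\le p<\infty$ and $\sigma>0$. Let $f,g\in L^\infty(I;B^{s_p}_{p,1})$ be divergence free, and assume that for some nonnegative sequences $\alpha,\beta$
\begin{equation}\label{A.6}
\|f_k^\sharp g_l^\sharp\|_{L^p(I\times\R^n)}\le\kappa\,2^{\sigma\min(k,l)}\alpha_k\beta_l\qquad\hbox{for all }k,l .
\end{equation}
Let $c_j$ and $d_j$ be the norms in $L^p(I\times\R^n)$ of $\cC_j(f,g)$ and $\Delta_j\PP(f\cdot\na g)$. Then
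\begin{gather}
c_j\le C\kappa\sum_{l\ge j-4}2^{j-l}\big(|\alpha|_{1+\sigma}\beta_l+|\beta|_{1+\sigma}\alpha_l\big),\label{A.7}\\
|c|_\sigma\le C\kappa|\alpha|_{1+\sigma}|\beta|_\sigma,\qquad |d|_\sigma\le C\kappa|\alpha|_\sigma|\beta|_{1+\sigma},\label{A.8}\\
\sum_{j\le J}2^{(1+\sigma)j}c_j\le C\kappa|\alpha|^{(J)}|\beta|^{(J)},\label{A.9}
\end{gather}
with $C$ independent of $J$.
\end{Lemma}

\begin{proof}
The Littlewood--Paley series of $f(t)$ and $g(t)$ converge in $W^{1,p}\cap L^\infty$. We may therefore expand in the pairs $(f_k,g_l)$. Fix $t$ and write $N_{kl}=\|f_k^\sharp g_l^\sharp\|_p$. Since $f_k$ is divergence free, Proposition \ref{P2.1}(iii) and \eqref{A.3} give
\begin{equation}\label{A.11}
\|\Delta_j\PP(f_k\cdot\na g_l)\|_p\le C2^jN_{kl}.
\end{equation}
We distinguish three regions.

(a) Let $|l-j|\le4$. We claim that $\|\cC_j(f_k,g_l)\|_p\le C2^{\min(k,j)}N_{kl}$. If $k\ge j-4$, this follows from \eqref{A.11} and $|\na\Delta_jg_l|\le C2^jg_l^\sharp$. If $k\le j-5$, then $j\ge4$, so $\Delta_j\PP$ has the kernel $2^{jn}G(2^jy)$, where $G$ is a matrix of Schwartz functions. Since $\Delta_jg_l=\Delta_j\PP g_l$,
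$$\cC_j(f_k,g_l)(x)=\int2^{jn}G(2^jy)\big[(f_k(x)-f_k(x-y))\cdot\na g_l(x-y)\big]dy .$$
By \eqref{A.3}, the bracket is at most $C2^{k+j}|y|(1+2^j|y|)^{2n+2}f_k^\sharp(x)g_l^\sharp(x)$. This proves the claim.

(b) Let $l\le j-5$. Then $\cC_j(f_k,g_l)=-\Delta_j\PP(f_k\cdot\na g_l)$, and this vanishes unless $|k-j|\le2$. Since $j\ge4$, the operator $\Delta_j\PP$ is bounded on $L^p$. So by \eqref{A.3} the norm is at most $C2^lN_{kl}$.

(c) Let $l\ge j+5$. Again $\cC_j(f_k,g_l)=-\Delta_j\PP(f_k\cdot\na g_l)$. This vanishes unless $|k-l|\le2$, and we use \eqref{A.11}.

Taking $L^p$ norms in time and using \eqref{A.6}, we obtain
$$c_j\le C\kappa({\rm I}_j+{\rm II}_j+{\rm III}_j),\qquad d_j\le C\kappa({\rm I}'_j+{\rm II}_j+{\rm III}_j),$$
where
\begin{align*}
{\rm I}_j&=\sum_{|l-j|\le4}\beta_l\sum_k2^{(1+\sigma)\min(k,j)}\alpha_k,&
{\rm I}'_j&=2^j|\alpha|_\sigma\sum_{|l-j|\le4}\beta_l,\\
{\rm II}_j&=\sum_{|k-j|\le2}\alpha_k\sum_{l\le j}2^{(1+\sigma)l}\beta_l,&
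{\rm III}_j&=2^j\sum_{l\ge j+5}\ \sum_{|k-l|\le2}2^{\sigma l}\alpha_k\beta_l .
\end{align*}
For \eqref{A.7}, we bound the inner sums in ${\rm I}_j$ and ${\rm II}_j$ by $|\alpha|_{1+\sigma}$ and $|\beta|_{1+\sigma}$. In ${\rm III}_j$ we use $2^{\sigma l}\alpha_k\le C2^{-l}|\alpha|_{1+\sigma}$.

For \eqref{A.8}, it is immediate that $|{\rm I}|_\sigma\le C|\alpha|_{1+\sigma}|\beta|_\sigma$ and $|{\rm I}'|_\sigma\le C|\alpha|_\sigma|\beta|_{1+\sigma}$. The inner sum in ${\rm II}_j$ is at most $\min(2^j|\beta|_\sigma,|\beta|_{1+\sigma})$. Summing first in $j$, we also get
$$|{\rm III}|_\sigma\le C\sum_{|k-l|\le2}2^{(1+2\sigma)l}\alpha_k\beta_l .$$
Hence $|{\rm II}|_\sigma+|{\rm III}|_\sigma$ is bounded by the right-hand sides of both inequalities in \eqref{A.8}.

For \eqref{A.9}, let $j\le J$. Since $\gamma\le1+\sigma$, the inner sums in ${\rm I}_j$ and ${\rm II}_j$ are at most $|\alpha|^{(J)}$ and $|\beta|^{(J)}$. This gives the bound for these two terms. Since $2\gamma=2+\sigma$, we have
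$$\sum_{j\le\min(J,l)}2^{(2+\sigma)j}2^{\sigma l}\le C\big(2^{(1+\sigma)l-\gamma(l-J)_+}\big)^2,$$
which gives the bound for ${\rm III}_j$.
\end{proof}

Finally, we recover the classical estimate used in Section 5. By \eqref{A.4} and $K_k\le2^{kn}$, functions independent of time on an interval of length one satisfy \eqref{A.6} with $\sigma=\frac np$, $\alpha_k=\|f_k\|_p$, $\beta_l=\|g_l\|_p$ and $\kappa=C$. Thus \eqref{A.7} gives, for $1\le p<\infty$,
\begin{equation}\label{A.10}
\sum_j2^{j(1+n/p)}\|\cC_j(f,g)\|_p\le C\|f\|_{B^{1+n/p}_{p,1}}\|g\|_{B^{1+n/p}_{p,1}} .
\end{equation}

\begin{thebibliography}{99}

\bibitem{Ali} Alinhac S., {\it The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math., 145 (2001), 597--618.

\bibitem{AK} Andersson L. and Kapitanski L., {\it Cauchy problem for incompressible neo-Hookean materials}, Arch. Ration. Mech. Anal., 247 (2023).

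\bibitem{BCD} Bahouri H., Chemin J.-Y. and Danchin R., {\it Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{BSS} Bardos C., Sulem C. and Sulem P.-L., {\it Longtime dynamics of a conductive fluid in the presence of a strong magnetic field}, Trans. Amer. Math. Soc., 305 (1988), 175--191.

\bibitem{Bon} Bony J.-M., {\it Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup., 14 (1981), 209--246.

\bibitem{Bon2} Bony J.-M., {\it Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace}, Journ\'ees \'Equations aux d\'eriv\'ees partielles, Saint-Jean-de-Monts, 1987.

\bibitem{BL} Bourgain J. and Li D., {\it Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math., 201 (2015), 97--157.

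\bibitem{CKS} Caflisch R. E., Klapper I. and Steele G., {\it Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD}, Comm. Math. Phys., 184 (1997), 443--455.

\bibitem{CL} Cai Y. and Lei Z., {\it Global well-posedness of the incompressible magnetohydrodynamics}, Arch. Ration. Mech. Anal., 228 (2018), 969--993.

\bibitem{CM} Chen Q. and Miao C., {\it Existence theorem and blow-up criterion of the strong solutions to the two-fluid MHD equation in $\R^3$}, J. Differential Equations, 239 (2007), 251--271.

\bibitem{CMZ} Chen Q., Miao C. and Zhang Z., {\it On the well-posedness of the ideal MHD equations in the Triebel--Lizorkin spaces}, Arch. Ration. Mech. Anal., 195 (2010), 561--578.

\bibitem{FV} Friedlander S. and Vishik M. M., {\it Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett., 66 (1991), 2204--2206.

\bibitem{Gia} Giardi M., {\it Ideal MHD below the classical well-posedness threshold}, arXiv:2609.01093.

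\bibitem{Gli} Glimm J., {\it Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math., 18 (1965), 697--715.

\bibitem{GS} Goldreich P. and Sridhar S., {\it Toward a theory of interstellar turbulence. II. Strong Alfv\'enic turbulence}, Astrophys. J., 438 (1995), 763--775.

\bibitem{HXY} He L.-B., Xu L. and Yu P., {\it On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves}, Ann. PDE, 4 (2018).

\bibitem{IT} Ifrim M. and Tataru D., {\it Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi, 11 (2023).

\bibitem{LY} Li M. and Yu P., {\it On the rigidity from infinity for nonlinear Alfv\'en waves}, J. Differential Equations, 283 (2021), 163--215.

\bibitem{LH} Lifschitz A. and Hameiri E., {\it Local stability conditions in fluid dynamics}, Phys. Fluids A, 3 (1991), 2644--2651.

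\bibitem{MY} Miao C. and Yuan B., {\it Well-posedness of the ideal MHD system in critical Besov spaces}, Methods Appl. Anal., 13 (2006), 89--106.

\bibitem{PV} Planchon F. and Vega L., {\it Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er., 42 (2009), 261--290.

\bibitem{Sch} Schmidt P. G., {\it On a magnetohydrodynamic problem of Euler type}, J. Differential Equations, 74 (1988), 318--335.

\bibitem{Sec} Secchi P., {\it On the equations of ideal incompressible magneto-hydrodynamics}, Rend. Sem. Mat. Univ. Padova, 90 (1993), 103--119.

\bibitem{Tao} Tao T., {\it Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ., 1 (2004), 27--49.

\bibitem{WYY} Wan Z., Ye W. and Yin Z., {\it Strong ill-posedness for the MHD system in the supercritical regime: inviscid and viscous}, arXiv:2608.02330.

\bibitem{WZ} Wei D. and Zhang Z., {\it Global well-posedness of the MHD equations in a homogeneous magnetic field}, Anal. PDE, 10 (2017), 1361--1406.

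\bibitem{Zh} Zhang H., preprint on low regularity solutions of the ideal incompressible MHD equations in Lagrangian coordinates, arXiv.

\end{thebibliography}
\end{document}
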